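\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Optimal regularity for the anisotropic $p$-Laplacian]{Optimal Planar Regularity and the $C^{p'}$ Problem for the Anisotropic $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal gradient H\"older exponent for planar solutions of
\[
\Div\big(H(\nabla u)^{p-1}\nabla H(\nabla u)\big)=0
\]
for every smooth uniformly convex norm $H$ and every $p>1$. It depends on $H$ only through one eigenvalue $\Lambda(H)$ of the Hilbert--Brunn--Minkowski operator, whose range over these norms is exactly $(3,\infty)$. For $p>2$, the anisotropic version of the $C^{p'}$-regularity conjecture holds in the plane if and only if $\Lambda(H)<2p$. In every dimension $n\ge2$ and for every $p>2$, it fails for suitable real analytic norms. The proof compares a solution with the Legendre transforms of a two-dimensional space of explicit functions.
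\end{abstract}

\subjclass[2020]{35J92, 35B65, 30C62, 52A10}
\keywords{Finsler $p$-Laplacian, optimal regularity, Legendre transform}
\maketitle
\tableofcontents

\section{Introduction}

Let $p\in(1,\infty)$ and $p'=\frac p{p-1}$, let $H$ be a norm on $\R^n$, $n\ge2$, and put $f=\frac1pH^p$. We study the equation
\begin{equation}\label{eq}
-\Div\nabla f(\nabla u)=g\qquad\text{in }\Omega\subset\R^n
\end{equation}
with bounded $g$. The convex conjugate $f^*$ satisfies $\nabla f(\nabla f^*(x))=x$ and therefore solves \eqref{eq} with $g=-n$; see Cellina \cite{Cellina} for its use as a barrier. Since $f^*$ is homogeneous of degree $p'$, for $p>2$ solutions are in general no better than $C^{p'}:=C^{1,\frac1{p-1}}$.

For the Euclidean norm, the $C^{p'}$-regularity conjecture says that this regularity always holds. It was proved in the plane by Ara\'ujo, Teixeira and Urbano \cite{ATU}, and very recently in all dimensions by Lee and Oh \cite{LO}; see also \cite{BDN}. The main point is that $p$-harmonic functions are strictly more regular than $f^*$. In the plane their optimal exponent for $p>2$ is
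\begin{equation}\label{IM}
\frac{p+\sqrt{p^2+12p-12}}{6(p-1)},
\end{equation}
by the work of Iwaniec and Manfredi \cite{IM} and Aronsson \cite{Ar}. Uniform planar estimates below the optimal order are discussed in \cite{MSTU}. Sharp planar exponents have also been found recently for the orthotropic equation, in which $H$ is the $\ell^p$-norm \cite{Ortho}.

For a general smooth uniformly convex norm, solutions are of class $C^{1,\gamma}$ for some $\gamma>0$ \cite{DB,To}, and the stress $\nabla f(\nabla u)$ has square integrable derivatives \cite{ACF}. This leaves two questions. What is the optimal exponent? Does the $C^{p'}$ theorem depend on the Euclidean structure? To our knowledge both were open, even for $n=2$. We answer them completely in the plane. For $n\ge3$ we show that the $C^{p'}$ theorem can fail, but we do not characterize the norms for which it holds.

\subsection{Admissible norms and their spectrum}
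A \emph{solution} of \eqref{eq} is a function $u\in W^{1,p}_{\rm loc}(\Omega)$ that satisfies the equation in the sense of distributions. We call a norm $H$ \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item $H\in C^\infty(\R^n\setminus\{0\})$;
\item $D^2(H^2)(\xi)$ is positive definite for every $\xi\ne0$.
\end{enumerate}

For any norm on $\R^2$ we write $h(\theta)=H(\cos\theta,\sin\theta)$. By convexity, $S=h''+h$ is a nonnegative measure on $\mathbb T=\R/2\pi\mathbb Z$. For $\phi\in W^{1,2}(\mathbb T)$ let
\[
Q_H(\phi)=\int_{\mathbb T}h^2|\phi'|^2\dd\theta,
\qquad
m_H(\phi)=\int_{\mathbb T}\phi^2h\dd S .
\]

\begin{definition}\label{def:L}
We denote by $\Lambda(H)$ the infimum of all $\lambda>0$ such that $Q_H\le\lambda m_H$ on some five-dimensional subspace of $W^{1,2}(\mathbb T)$. If there is no such $\lambda$, we set $\Lambda(H)=\infty$.
\end{definition}

If $H$ is admissible, then $h''+h$ is smooth and positive. The periodic problem
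\begin{equation}\label{SL}
-(h^2\phi')'=\lambda\,h(h''+h)\,\phi\qquad\text{on }\mathbb T
\end{equation}
then has eigenvalues $0=\lambda_0<\lambda_1=\lambda_2=1<\lambda_3\le\lambda_4<\dots$, and $\Lambda(H)=\lambda_4$; see \S\,\ref{sec:SL}. In convex geometry, \eqref{SL} is known as the eigenvalue problem for the Hilbert--Brunn--Minkowski operator \cite{KM}. We define $k=k(p,H)>1$ by
\begin{equation}\label{def:k}
k(k+p-2)=(p-1)\Lambda(H).
\end{equation}

\subsection{The main results}
We begin with the homogeneous equation.

\begin{theo}[Optimal regularity]\label{thm:1}
Let $p>1$, let $H$ be an admissible norm on $\R^2$, and let $u$ solve \eqref{eq} with $g=0$. Then $|\nabla u|^{k-2}\nabla u$ is locally Lipschitz, and for every disc $B_R\Subset\Omega$ we have
\begin{equation}\label{est:1}
\big[|\nabla u|^{k-2}\nabla u\big]_{0,1;B_{R/2}}\le\frac{C}{R}\sup_{B_R}|\nabla u|^{k-1},
\end{equation}
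where $C=C(p,H)$. In particular, $u\in C^{1,\frac1{k-1}}_{\rm loc}$ if $k\ge2$, and $u\in C^2$ if $k<2$.

The exponent $k$ cannot be lowered. There is an entire solution $U$, positively homogeneous of degree $\frac k{k-1}$, which is smooth and has no critical point in $\R^2\setminus\{0\}$.
\end{theo}

For the Euclidean norm we have $\Lambda=4$, and $\frac1{k-1}$ equals \eqref{IM}. In general, $k<2$ is equivalent to $\Lambda(H)<2p'$, and $k<p$ is equivalent to $\Lambda(H)<2p$.

\begin{theo}[The $C^{p'}$ problem]\label{thm:2}
Let $p>2$ and let $H$ be an admissible norm on $\R^2$. The following statements are equivalent.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Lambda(H)<2p$.
\item There is $C=C(p,H)$ such that all bounded solutions of \eqref{eq} in $B_1$ satisfy
\[
[\nabla u]_{0,\frac1{p-1};B_{1/2}}\le C\Big(\|u\|_{L^\infty(B_1)}+\|g\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
\]
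\item Every solution of \eqref{eq} with bounded $g$ belongs to $C^{p'}_{\rm loc}$.
\end{enumerate}
\end{theo}

The next result shows which norms satisfy this criterion.

\begin{theo}[Dependence on the norm]\label{thm:3}
The following hold in the plane.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item On the set of all norms, $\Lambda$ is continuous with values in $[0,\infty]$ under locally uniform convergence, and it is invariant under linear changes of variables.
\item $\Lambda(H)=\infty$ if and only if the unit ball of $H$ is a parallelogram.
\item For the $\ell^r$-norm, $1<r<\infty$, we have $\Lambda=2\max\{r,r'\}$.
\item The range of $\Lambda$ on admissible norms is $(3,\infty)$.
\end{enumerate}
\end{theo}

\begin{cor}\label{cor}
\textnormal{(1)} For every $n\ge2$, $p>1$ and $\beta\in(0,1)$ there is an admissible norm on $\R^n$, real analytic away from the origin, for which \eqref{eq} with $g=0$ has an entire solution that is not in $C^{1,\beta}_{\rm loc}$. In particular, the anisotropic version of the $C^{p'}$ conjecture is false for all $n\ge2$ and $p>2$.

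\textnormal{(2)} For every $\delta>0$ there is $p_o(\delta)\ge2$ with the following property. The statements of Theorem~\ref{thm:2} hold for all $p>p_o$ and all admissible planar norms whose unit ball has Banach--Mazur distance at least $1+\delta$ from the square.
\end{cor}

The threshold $p_o$ does not depend on any curvature bound for the unit ball.

\subsection{Novelty and main tools}
In the plane, the Legendre transform turns the homogeneous equation into the linear equation
\begin{equation}\label{hod}
\tr\big(A(\xi)^{-1}D^2V(\xi)\big)=0,\qquad A=D^2f.
\end{equation}
This is the classical hodograph method, on which \cite{Ar,IM} are based. We do not transform the unknown solution, whose gradient may be many-to-one. Instead, we use the eigenfunctions for $\lambda_3$ and $\lambda_4$ to build a linear family $V_c$, $c\in\R^2$, of solutions of \eqref{hod}. For $c\neq0$ their gradients are homeomorphisms of the plane, and their Legendre transforms serve as barriers.

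Fix a point $x_o$. If $\nabla u(x)\ne\nabla u(x_o)$, exactly one barrier can be translated so that its gradient agrees with $\nabla u$ at both points. Its parameter $c(x)$ is determined by
\[
x-x_o=\nabla V_{c}(\nabla u(x))-\nabla V_{c}(\nabla u(x_o)).
\]
The key observation is that $x\mapsto c(x)$ is quasiregular. The maximum principle for $1/c$ then bounds $|c|$ from below, so $\nabla u$ inherits the modulus of continuity of the barriers with no loss in the exponent.

Several ingredients come from earlier work. Quasiregularity of the gradient is due to Bojarski and Iwaniec \cite{BI} in the Euclidean case. Linear families of quasiconformal maps are studied in \cite{AN,BDIS}. Topological comparison with explicit saddle solutions is classical for minimal graphs \cite{FO}, and two-point estimates are central in \cite{LO,Ortho}. The passage to bounded right-hand sides follows the iteration in \cite{ATU}. In the borderline case $\Lambda=2p$ we use a logarithmic perturbation, a device also used in \cite{MWZ}.

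\subsection{Explicit barriers in two examples}\label{sec:ex}
Let $p=2$ and $H(\xi)=|\xi|$, and identify $\R^2$ with $\CC$. We may take $V_c(\xi)=\frac12\operatorname{Re}(\bar c\,\xi^2)$, so that $\nabla V_c(\xi)=c\,\bar\xi$. With the holomorphic function $F=\partial_1u-i\partial_2u$ we obtain
\[
\frac1{c(x)}=\frac{F(x)-F(x_o)}{x-x_o}.
\]
In this case our argument is the usual proof of the Schwarz lemma.

Now let $H$ be the $\ell^r$-norm and $p=r$. Away from the axes, $A$ is diagonal with entries $(r-1)|\xi_i|^{r-2}$. Hence
\begin{equation}\label{ex:r}
|\xi_1|^r-|\xi_2|^r\qquad\text{and}\qquad\xi_1\xi_2
\end{equation}
solve \eqref{hod} there. They will give the eigenvalues $2r$ and $2r'$. Consequently, for $p>2$, admissible norms close enough to the $\ell^r$-norm have the $C^{p'}$ property if $p'<r<p$. They fail to have it if $r>p$ or $r<p'$.

\section{Notation and preliminaries}

We write $[\,\cdot\,]_{0,\beta;G}$ for the H\"older seminorm on $G$, and $\|\cdot\|$ for the operator norm of a matrix. Until \S\,\ref{sec:norm}, $H$ is an admissible norm on $\R^2$ unless stated otherwise. Constants depend only on $p$ and $H$, except where further dependence is indicated. By (A1), (A2) and homogeneity, there are $\nu>0$ and $K\ge1$ such that
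\begin{equation}\label{ell}
\nu|\xi|^{p-2}I\le A(\xi)\le K\nu|\xi|^{p-2}I\qquad\text{for }\xi\ne0.
\end{equation}

\subsection{Classical estimates}
Solutions of \eqref{eq} with bounded $g$ are locally bounded. By \cite{DB,To} there is $\gamma\in(0,1)$ such that solutions in $B_1$ satisfy
\begin{equation}\label{DBT}
\|u\|_{C^{1,\gamma}(B_r)}\le C(r)\Big(\|u\|_{L^\infty(B_1)}+\|g\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big)\qquad\text{for }r<1.
\end{equation}
If $g=0$, Schauder theory shows that $u$ is smooth in $\{\nabla u\ne0\}$, where
\begin{equation}\label{nondiv}
\tr\big(A(\nabla u)D^2u\big)=0.
\end{equation}

\begin{lem}\label{lem:nondeg}
Let $u$ solve \eqref{eq} in $B_1$ with $|g|\le1$, $|\nabla u|\le L$ and $|\nabla u(0)|=1$. Then for every $\beta\in(0,1)$ we have
\[
|\nabla u(x)-\nabla u(0)|\le C(L,\beta)|x|^\beta\qquad\text{for }x\in B_1.
\]
\end{lem}

\begin{proof}
By \eqref{DBT} there is $\varrho=\varrho(L)\le\frac12$ such that $|\nabla u-\nabla u(0)|\le\frac12$ in $B_\varrho$. The equation is uniformly elliptic in this disc, and difference quotients give $u\in W^{2,2}_{\rm loc}(B_\varrho)$. Thus $u$ is a strong solution of $\tr(A(\nabla u)D^2u)=-g$, whose coefficients are bounded in $C^{0,\gamma}$. The interior $W^{2,q}$ theory \cite[Chapter~9]{GT} and Morrey's embedding give the claim in $B_{\varrho/2}$. Outside this disc it follows from $|\nabla u|\le L$.
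\end{proof}

\subsection{Quasiregular maps}
A continuous map $F\in W^{1,2}_{\rm loc}(G,\CC)$ on a planar domain is \emph{quasiregular} if $\|DF\|^2\le K'\det DF$ a.e.\ for some constant $K'$. We use the following consequences of the Sto\"ilow factorization \cite[\S\,5.5]{AIM}.
\begin{enumerate}[label=(Q\arabic*)]
\item A nonconstant quasiregular map is open, and the preimage of a point has no accumulation point in $G$. In particular, $|F|$ satisfies the maximum principle.
\item Isolated singularities of bounded quasiregular maps are removable.
\item If $G=\CC$, then $F=P\circ\chi$, where $P$ is entire and $\chi$ is a sense-preserving homeomorphism of $\CC$.
\end{enumerate}

\begin{lem}\label{lem:alg}
Let $A$ be a positive definite symmetric $2\times2$ matrix whose eigenvalues have ratio at most $K$. Let $X,Y$ be symmetric with $\tr(AX)=0=\tr(A^{-1}Y)$. Then
\[
\|X\|^2\le-K\det X,\qquad\|Y\|^2\le-K\det Y,\qquad\|I-YX\|^2\le K\det(I-YX).
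\]
\end{lem}

\begin{proof}
In an orthonormal eigenbasis of $X$, its eigenvalues satisfy $A_{11}x_1+A_{22}x_2=0$, where $K^{-1}\le A_{11}/A_{22}\le K$. This gives the first inequality, and the second follows in the same way.

The matrices $\widetilde X=A^{1/2}XA^{1/2}$ and $\widetilde Y=A^{-1/2}YA^{-1/2}$ are symmetric and trace free, so they act on $\CC$ as $z\mapsto a\bar z$ and $z\mapsto b\bar z$. Hence $R=I-\widetilde Y\widetilde X$ is multiplication by $1-b\bar a$, and $\|R\|^2=\det R$. The third inequality follows from $I-YX=A^{1/2}RA^{-1/2}$.
\end{proof}

\begin{lem}\label{lem:qr}
Let $w\in C^1(G)$ be smooth in $\{\nabla w\ne0\}$ and satisfy $\|D^2w\|^2\le-K\det D^2w$ there. Then $\partial_1w-i\partial_2w$ is quasiregular in $G$.
\end{lem}

\begin{proof}
Let $v=(\pm\partial_1w-\varepsilon)_+$ with $\varepsilon>0$, and let $\eta\in C_c^\infty(G)$. Then $\eta^2v$ is Lipschitz and has compact support in the set where $w$ is smooth. Integration by parts gives
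\begin{align*}
\int_{\{v>0\}}\eta^2\|D^2w\|^2\dd x
&\le K\bigg|\int_G\eta^2\,\mathrm dv\wedge\mathrm d(\partial_2w)\bigg|\\
&\le2K\int_{\{v>0\}}v\,|\eta|\,|\nabla\eta|\,\|D^2w\|\dd x.
\end{align*}
The left-hand side is therefore at most $4K^2\int|\nabla w|^2|\nabla\eta|^2\dd x$. We let $\varepsilon\downarrow0$ and treat $\partial_2w$ likewise, which gives $w\in W^{2,2}_{\rm loc}(G)$. Since $D^2w=0$ a.e.\ on $\{\nabla w=0\}$, the distortion inequality holds a.e.\ in $G$.
\end{proof}

\subsection{The periodic eigenvalue problem}\label{sec:SL}
We recall the oscillation theorem \cite[Chapter~2]{BES}. Consider $-(a\phi')'=\lambda b\phi$ with periodic boundary conditions, where $a$ is continuous and positive, and $b$ is integrable and positive a.e. The eigenvalues satisfy
\[
\lambda_0<\lambda_1\le\lambda_2<\lambda_3\le\lambda_4<\cdots
\]
and are given by the min-max principle. An eigenfunction for $\lambda_0$ has no zero. An eigenfunction for $\lambda_{2j-1}$ or $\lambda_{2j}$ has exactly $2j$ zeros per period, all of them simple.

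With $\psi=h\phi$ we have $(h^2\phi')'=h\psi''-h''\psi$, so \eqref{SL} is equivalent to
\begin{equation}\label{Hill}
-\psi''-\psi=(\lambda-1)\,\frac{h''+h}{h}\,\psi .
\end{equation}
The solutions $\psi=h,\cos,\sin$ show that $\lambda_0=0$ and $\lambda_1=\lambda_2=1$. Hence $\lambda_3>1$. The min-max principle gives $\lambda_4=\Lambda(H)$.

\section{Construction of barriers}\label{sec:bar}

\subsection{Homogeneous solutions of the hodograph equation}
We regard functions of $\theta$ as functions on $\R^2\setminus\{0\}$ that are homogeneous of degree zero.

\begin{lem}\label{lem:sep}
Let $\kappa\in\R$, $\phi\in C^2(\mathbb T)$ and $V=H^\kappa\phi$. Then
\begin{equation}\label{sep}
\tr\big(A^{-1}D^2V\big)=H^{\kappa-p}\bigg[\frac{\kappa(\kappa+p-2)}{p-1}\,\phi+\frac{(h^2\phi')'}{h(h''+h)}\bigg].
\end{equation}
\end{lem}

\begin{proof}
Fix $\xi\ne0$ and choose $\tau\ne0$ with $\nabla H(\xi)\cdot\tau=0$. Since $\nabla H\cdot\xi=H$ and $D^2H\,\xi=0$, we have
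\[
A(\xi,\xi)=(p-1)H^p,\qquad A(\xi,\tau)=0,\qquad A(\tau,\tau)=H^{p-1}D^2H(\tau,\tau),
\]
where $A=A(\xi)$ is viewed as a bilinear form. Therefore
\[
\tr(A^{-1}D^2V)=\frac{D^2V(\xi,\xi)}{A(\xi,\xi)}+\frac{D^2V(\tau,\tau)}{A(\tau,\tau)}.
\]
By homogeneity, the first quotient equals $\frac{\kappa(\kappa-1)}{p-1}H^{\kappa-p}\phi$. For the second, write $V=H^{\kappa-1}\Psi$ with $\Psi=|\xi|\psi(\theta)$ and $\psi=h\phi$. The Hessian of $\Psi$ is $|\xi|^{-1}(\psi''+\psi)\,e_\theta\otimes e_\theta$, where $e_\theta$ is the angular unit vector. The same formula holds for $H$ with $h$ in place of $\psi$. Thus the second quotient equals
\[
H^{\kappa-p}\bigg[(\kappa-1)\phi+\frac{\psi''+\psi}{h''+h}\bigg]
=H^{\kappa-p}\bigg[\kappa\phi+\frac{(h^2\phi')'}{h(h''+h)}\bigg].
\]
Adding the two terms gives \eqref{sep}.
\end{proof}

Choose linearly independent eigenfunctions $\phi_3,\phi_4$ for $\lambda_3,\lambda_4$. Define $k_j>1$ by $k_j(k_j+p-2)=(p-1)\lambda_j$, so that $1<k_3\le k_4=k$. For $c=(c_1,c_2)\in\R^2$ we set
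\begin{equation}\label{def:V}
V_c=c_1H^{k_3}\phi_3+c_2H^{k_4}\phi_4 .
\end{equation}
Then $V_c\in C^1(\R^2)$ and $\nabla V_c(0)=0$. Away from the origin, $V_c$ is smooth and solves \eqref{hod} by Lemma~\ref{lem:sep}.

\begin{prop}\label{prop:bar}
For $c\ne0$ the following hold.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item $\nabla V_c$ is a homeomorphism of $\R^2$.
\item $D^2V_c(\xi)$ is invertible for every $\xi\ne0$.
\item There is $m=m(p,H)>0$ such that
\begin{equation}\label{low}
|\nabla V_c(\xi)-\nabla V_c(\eta)|\ge m\,|c|\,t^{k-2}|\xi-\eta|
\end{equation}
whenever $t=\max\{|\xi|,|\eta|\}\in(0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1: Proof of (1).} By \eqref{ell} and Lemmas~\ref{lem:alg} and~\ref{lem:qr}, the map $F=\partial_1V_c-i\partial_2V_c$ is quasiregular in $\CC$. Let $W=H^\kappa\phi$ be the nonzero homogeneous part of $V_c$ of highest degree. Then $\kappa>1$, and $\phi$ is an eigenfunction for $\lambda_3$ or $\lambda_4$. So $v=h^\kappa\phi$ has exactly four zeros, all simple. In complex notation,
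\[
\nabla W(re^{i\theta})=r^{\kappa-1}e^{i\theta}\big(\kappa v(\theta)+iv'(\theta)\big).
\]
The closed curve $\kappa v+iv'$ avoids the origin. It meets the imaginary axis exactly four times and crosses it clockwise each time. Its winding number is therefore $-2$, and that of $\nabla W$ along circles is $-1$.

Since $\nabla V_c-\nabla W=o(|\xi|^{\kappa-1})$ at infinity, $F$ is proper and has winding number $1$ along large circles. The entire function in (Q3) is thus a polynomial of degree one. This proves (1).

\textit{Step 2: Proof of (2).} By homogeneity,
\[
D^2V_c(\xi)\,\xi=\nabla V_{\tilde c}(\xi),\qquad\tilde c=\big((k_3-1)c_1,(k_4-1)c_2\big)\ne0.
\]
By (1), $\nabla V_{\tilde c}$ vanishes only at the origin. Hence $D^2V_c(\xi)\ne0$, and Lemma~\ref{lem:alg} gives $\det D^2V_c(\xi)<0$.

\textit{Step 3: Proof of (3).} First let $t=1$. If \eqref{low} failed, there would be $|c^j|=1$ and $\xi_j\ne\eta_j$ with $\max\{|\xi_j|,|\eta_j|\}=1$ and
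\[
\frac{|\nabla V_{c^j}(\xi_j)-\nabla V_{c^j}(\eta_j)|}{|\xi_j-\eta_j|}\to0.
\]
Pass to a subsequence with limits $c,\xi,\eta$. If $\xi\ne\eta$, this contradicts (1). If $\xi=\eta$, then $|\xi|=1$ and $D^2V_c(\xi)$ annihilates a unit vector, which contradicts (2).

For $t\le1$ we have $\nabla V_c(\xi)=\nabla V_{c(t)}(\xi/t)$, where $c(t)=(t^{k_3-1}c_1,t^{k_4-1}c_2)$. Since $|c(t)|\ge t^{k-1}|c|$, the general case follows from the case $t=1$.
\end{proof}

\subsection{The extremal solution}

\begin{lem}\label{lem:U}
There is an entire solution $U$ with the properties stated in Theorem~\ref{thm:1}.
\end{lem}

\begin{proof}
Let $V=H^k\phi_4$ and $\zeta=(\nabla V)^{-1}$. By Proposition~\ref{prop:bar}, $\zeta$ is continuous and homogeneous of degree $\frac1{k-1}$. It is smooth and nonzero away from the origin. The Legendre transform
\[
U(x)=x\cdot\zeta(x)-V(\zeta(x))
\]
is homogeneous of degree $\frac k{k-1}$ and of class $C^1$, with $\nabla U=\zeta$. For $x\ne0$ we have $D^2U=Y^{-1}$, where $Y=D^2V(\zeta)$. For $2\times2$ matrices,
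\[
\tr(AY^{-1})=\frac{\det A}{\det Y}\tr(A^{-1}Y).
\]
Hence $U$ satisfies \eqref{nondiv} away from the origin. The field $\nabla f(\nabla U)$ is continuous, so its distributional divergence vanishes in all of $\R^2$.
\end{proof}

\section{A Lipschitz bound and proof of Theorem~\ref{thm:1}}

We write $Z(\xi)=|\xi|^{k-2}\xi$, with $Z(0)=0$. Since $k>1$, we have the elementary equivalence
\begin{equation}\label{Z}
C^{-1}t^{k-2}|\xi-\eta|\le|Z(\xi)-Z(\eta)|\le C\,t^{k-2}|\xi-\eta|,\qquad t=\max\{|\xi|,|\eta|\}>0.
\end{equation}

\begin{prop}\label{prop:lip}
Let $u$ solve \eqref{eq} in $B_1$ with $g=0$ and $|\nabla u|\le1$. Then
\[
|Z(\nabla u(x))-Z(\nabla u(x_o))|\le C_o|x-x_o|\qquad\text{for all }x,x_o\in B_{1/2},
\]
where $C_o=C_o(p,H)$.
\end{prop}

\begin{proof}
We may assume that $\nabla u$ is not constant. By \eqref{nondiv} and Lemmas~\ref{lem:alg} and~\ref{lem:qr}, the map $\partial_1u-i\partial_2u$ is quasiregular. By (Q1), the critical points of $u$ are isolated. By continuity it is therefore enough to consider $x_o$ with $\xi_o:=\nabla u(x_o)\ne0$. The set
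\[
E=\big\{x\in B_1:\nabla u(x)\in\{0,\xi_o\}\big\}
\]
contains $x_o$ and has no accumulation point in $B_1$.

\textit{Step 1: The barrier through two points.} Define the $2\times2$ matrix $M(\xi)$ by
\[
M(\xi)c=\nabla V_c(\xi)-\nabla V_c(\xi_o)\qquad\text{for }c\in\R^2.
\]
By Proposition~\ref{prop:bar}\,(1), $M(\xi)$ is invertible for $\xi\ne\xi_o$. Since $\R^2\setminus\{\xi_o\}$ is connected, $\det M$ has constant sign there. Replacing $\phi_3$ by $-\phi_3$ if necessary, we assume that this sign is positive.

For $|\xi|\le1$ we have
\begin{equation}\label{M}
\|M(\xi)\|\le C_1\qquad\text{and}\qquad\|M(\xi)\|\le C(\xi_o)|\xi-\xi_o|,
\end{equation}
where $C_1$ depends only on $p$ and $H$. The second bound holds because the functions $V_c$ are smooth near $\xi_o$. Combining it with \eqref{low}, in which $|\xi_o|\le t\le1$, we find $K_1=K_1(\xi_o)$ with
\begin{equation}\label{cond}
\|M(\xi)\|\,\|M(\xi)^{-1}\|\le K_1\qquad\text{for }|\xi|\le1,\ \xi\ne\xi_o.
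\end{equation}
The value of $K_1$ will not enter the final estimate. We define a smooth map $c\colon B_1\setminus E\to\R^2\setminus\{0\}$ by
\begin{equation}\label{def:c}
M(\nabla u(x))\,c(x)=x-x_o .
\end{equation}

\textit{Step 2: The map $c$ is quasiregular.} Differentiating \eqref{def:c} gives
\[
M\,Dc=I-YX,\qquad X=D^2u(x),\qquad Y=D^2V_{c(x)}(\nabla u(x)),
\]
where $M=M(\nabla u(x))$. By \eqref{nondiv} and \eqref{hod}, Lemma~\ref{lem:alg} applies with $A=A(\nabla u(x))$. For $2\times2$ matrices with positive determinant we have $\|M^{-1}\|^2\det M=\|M\|\,\|M^{-1}\|$. Hence \eqref{cond} yields
\[
\|Dc\|^2\le K\|M^{-1}\|^2\det(M\,Dc)\le KK_1\det Dc .
\]

\textit{Step 3: The maximum principle.} We regard $c$ as complex valued. Then $1/c$ is also quasiregular in $B_1\setminus E$, and \eqref{def:c} gives
\begin{equation}\label{1c}
\frac1{|c(x)|}\le\frac{\|M(\nabla u(x))\|}{|x-x_o|}.
\end{equation}
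The right-hand side is bounded. Away from $x_o$ this follows from the first bound in \eqref{M}. Near $x_o$ it follows from the second bound, because $u$ is smooth there. By (Q2), $1/c$ extends to a quasiregular map on $B_1$. By \eqref{1c} and continuity, its modulus is at most $4C_1$ on $\partial B_{3/4}$. By (Q1), the same bound holds in $B_{3/4}$.

For $x\in B_{1/2}\setminus E$ we now use \eqref{Z}, \eqref{low} and \eqref{def:c} to obtain
\[
|Z(\nabla u(x))-Z(\xi_o)|\le\frac{C}{m}\,\frac{|x-x_o|}{|c(x)|}\le\frac{4CC_1}{m}|x-x_o|.
\]
By continuity this also holds for $x\in E\cap B_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Estimate \eqref{est:1} follows from Proposition~\ref{prop:lip} by translation and scaling. If $k\ge2$, then \eqref{Z} gives $|\xi-\eta|^{k-1}\le C|Z(\xi)-Z(\eta)|$. Hence $\nabla u$ is locally H\"older continuous with exponent $\frac1{k-1}$.

Suppose that $k<2$. By \eqref{est:1} and \eqref{Z}, the function $|\nabla u|^{k-2}\|D^2u\|$ is bounded on the noncritical part of each compact subset of $\Omega$. At a critical point $x_o$ we have $|\nabla u(x)|=O(|x-x_o|^{1/(k-1)})=o(|x-x_o|)$. Thus $D^2u$ exists everywhere, vanishes at critical points, and is continuous. The last assertion is Lemma~\ref{lem:U}.
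\end{proof}

\section{Bounded right-hand sides and proof of Theorem~\ref{thm:2}}

In this section $p>2$ and $\beta=\frac1{p-1}$. If $u$ solves \eqref{eq}, then $r^{-1-\beta}u(r\,\cdot)$ solves it with right-hand side $g(r\,\cdot)$.

\subsection{Regularity below the threshold}

\begin{lem}\label{lem:it}
Suppose that $\Lambda(H)<2p$. There is $\delta\in(0,1)$ such that every solution of \eqref{eq} in $B_1$ with $|\nabla u|\le1$ and $|g|\le\delta$ satisfies
\[
|\nabla u(x)-\nabla u(0)|\le C|x|^\beta\qquad\text{for }x\in B_1.
\]
\end{lem}

\begin{proof}
\textit{Step 1: Decay at one scale.} Since $k<p$, we can fix $\tau\in(0,\frac12)$ with $(C_o\tau)^{1/(k-1)}\le\frac12\tau^\beta$. We claim that, for some $\delta\in(0,1)$, solutions in $B_1$ satisfy
\begin{equation}\label{step}
|\nabla u|\le1,\quad|g|\le\delta,\quad|\nabla u(0)|\le\delta
\quad\Longrightarrow\quad\sup_{B_\tau}|\nabla u|\le\tau^\beta .
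\end{equation}
Otherwise there are counterexamples $u_j$ with $\delta_j\to0$ and $u_j(0)=0$. By \eqref{DBT}, a subsequence converges in $C^1_{\rm loc}(B_1)$ to a solution $v$ of the homogeneous equation. It satisfies $|\nabla v|\le1$, $\nabla v(0)=0$ and $\sup_{B_\tau}|\nabla v|\ge\tau^\beta$. This contradicts Proposition~\ref{prop:lip} and the choice of $\tau$.

\textit{Step 2: Iteration.} Let $u$ be as in the statement, and put $a=|\nabla u(0)|$. We show by induction that
\[
\sup_{B_{\tau^j}}|\nabla u|\le\max\{\tau^{j\beta},a/\delta\}\qquad\text{for }j\ge0.
\]
This holds for $j=0$. If it holds for $j$ and $a/\delta\ge\tau^{j\beta}$, it also holds for $j+1$. If $a/\delta<\tau^{j\beta}$, we apply \eqref{step} to $\tau^{-j(1+\beta)}u(\tau^j\cdot)$. Consequently,
\begin{equation}\label{growth}
|\nabla u(x)|\le C(|x|^\beta+a)\qquad\text{for }x\in B_1.
\end{equation}

\textit{Step 3: Conclusion.} Put $r_o=a^{1/\beta}\le1$. For $|x|\ge r_o$ the assertion follows from \eqref{growth}. If $r_o>0$, the function $v=r_o^{-1-\beta}u(r_o\,\cdot)$ satisfies $|\nabla v(0)|=1$, and $|\nabla v|\le C$ in $B_1$ by \eqref{growth}. Lemma~\ref{lem:nondeg}, applied to $v$, gives the assertion for $|x|<r_o$.
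\end{proof}

\subsection{Failure at the threshold}

\begin{lem}\label{lem:log}
If $\Lambda(H)=2p$, then \eqref{eq} has a solution with bounded $g$ that is not in $C^{p'}_{\rm loc}$.
\end{lem}

\begin{proof}
Here $k=p$, so the solution $U$ from Lemma~\ref{lem:U} is homogeneous of degree $1+\beta$. Define
\[
G(x,s)=\nabla f\bigg(\nabla U(x)-\beta s\,U(x)\frac{x}{|x|^2}\bigg).
\]
Since $\nabla U\ne0$ on the unit circle, there is $s_o\in(0,1)$ such that the argument of $\nabla f$ does not vanish for $x\ne0$ and $|s|\le s_o$. On this set, $G$ is smooth and homogeneous of degree one in $x$. Moreover, $\Div_xG(x,0)=0$. Therefore
\begin{equation}\label{G}
|G|+|\partial_sG|\le C|x|,\qquad|\Div_xG|\le C|s|.
\end{equation}

In the disc $|x|<e^{-1/s_o}$, let $L=\log\frac1{|x|}$ and $u=L^\beta U$, with $u(0)=0$. Then $u$ is of class $C^1$ with $\nabla u(0)=0$, and $\nabla f(\nabla u)=L\,G(x,1/L)$. For $x\ne0$ we compute
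\[
\Div\nabla f(\nabla u)=L\,\Div_xG-\frac{x}{|x|^2}\cdot\Big(G-\frac1L\,\partial_sG\Big),
\]
where $G$ and its derivatives are evaluated at $(x,1/L)$. By \eqref{G} this is bounded. Since $\nabla f(\nabla u)$ is continuous, the identity also holds in the sense of distributions across the origin. Finally, $|\nabla u(x)|/|x|^\beta$ is comparable to $L^\beta$ and hence unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Assume (i), and let
\[
N=\sup_{B_{3/4}}|\nabla u|+\big(\delta^{-1}\|g\|_{L^\infty(B_1)}\big)^\beta .
\]
We may suppose that $N>0$. For $x_o\in B_{1/2}$, Lemma~\ref{lem:it} applies to $\frac4Nu(x_o+\frac14\,\cdot)$. It gives $|\nabla u(x)-\nabla u(x_o)|\le CN|x-x_o|^\beta$ for $|x-x_o|<\frac14$. For the remaining $x\in B_{1/2}$ this is immediate. Estimating $N$ by \eqref{DBT}, we obtain (ii).

Statement (iii) follows from (ii) by local boundedness and scaling. If $\Lambda(H)>2p$, then $k>p$, and the solution $U$ is not in $C^{p'}_{\rm loc}$. If $\Lambda(H)=2p$, then Lemma~\ref{lem:log} applies. Thus (iii) implies (i).
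\end{proof}

\section{Dependence on the norm and proof of Theorem~\ref{thm:3}}\label{sec:norm}

\subsection{Continuity and a lower bound}
For any planar norm, $Q_H$ vanishes only on constants, and $m_H(1)>0$. Hence $m_H$ is positive definite on every subspace on which $Q_H\le\lambda m_H$.

\begin{lem}\label{lem:cont}
If norms $H_j$ converge locally uniformly to a norm $H$, then $\Lambda(H_j)\to\Lambda(H)$.
\end{lem}

\begin{proof}
We have $h_j\to h$ uniformly. The nonnegative measures $S_j=h_j''+h_j$ thus converge to $S$ as distributions, and hence weakly as measures.

Suppose that $Q_H\le\lambda m_H$ on a five-dimensional space. On this space $Q_{H_j}\to Q_H$ and $m_{H_j}\to m_H$, and $m_H$ is positive definite. Hence $\limsup\Lambda(H_j)\le\lambda$, which proves upper semicontinuity.

Conversely, suppose that $\Lambda(H_j)<\lambda<\infty$ along a subsequence. Choose five-dimensional spaces on which $Q_{H_j}\le\lambda m_{H_j}$, with $m_{H_j}$-orthonormal bases $\phi_{j,1},\dots,\phi_{j,5}$. The derivatives $\phi_{j,i}'$ are bounded in $L^2$, and $\min|\phi_{j,i}|\le m_{H_j}(1)^{-1/2}$. Along a further subsequence, the basis functions therefore converge uniformly and weakly in $W^{1,2}(\mathbb T)$. Their limits are $m_H$-orthonormal. By weak lower semicontinuity, $Q_H\le\lambda m_H$ on their span. Thus $\Lambda(H)\le\lambda$.
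\end{proof}

The next proof also recovers the known bound $\lambda_3\ge2$, which is the infinitesimal form of the planar log-Brunn--Minkowski inequality \cite{BLYZ,KM}.

\begin{lem}\label{lem:3}
Every admissible planar norm satisfies $\Lambda(H)>3$.
\end{lem}

\begin{proof}
Since $H$ is even, $q=(h''+h)/h$ is $\pi$-periodic. Let $0=\mu_0<\mu_1\le\mu_2<\dots$ be the eigenvalues of \eqref{Hill} on $\R/\pi\mathbb Z$. Eigenfunctions for $\mu_1$ and $\mu_2$ have four zeros on $\mathbb T$, so $\mu_1=\lambda_3$ and $\mu_2=\lambda_4$.

The operator $-\partial_\theta^2-1$ is invertible on $\pi$-periodic functions. Its Green function is $\Gamma(\theta,\vartheta)=-\frac12|\sin(\theta-\vartheta)|$. By \eqref{Hill}, the integral operator with kernel $\Gamma$ on $L^2((0,\pi),q\dd\theta)$ has the eigenvalues $(\mu_j-1)^{-1}$. The only negative one is $-1$; let $\psi_0$ be a normalized eigenfunction for it. The kernel $\Gamma+\psi_0\otimes\psi_0$ is continuous and positive semidefinite. Since $\Gamma$ vanishes on the diagonal, Mercer's theorem gives
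\[
\sum_{j=1}^\infty\frac1{\mu_j-1}=\int_0^\pi\big(\Gamma(\theta,\theta)+\psi_0(\theta)^2\big)q\dd\theta=1 .
\]
All terms of the series are positive, and the first two are at least $(\lambda_4-1)^{-1}$. Hence $\lambda_4>3$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:3} and Corollary~\ref{cor}}
Admissible norms are dense among all planar norms. Indeed, convolving $h$ with a smooth, strictly positive approximate identity on $\mathbb T$ makes $h''+h$ smooth and positive.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
(1) Continuity is Lemma~\ref{lem:cont}. For admissible $H$ and $\Psi=|\xi|\psi(\theta)$, equation \eqref{Hill} is equivalent to
\[
H\,D^2\Psi=(1-\lambda)\,\Psi\,D^2H .
\]
This identity is preserved when $H$ and $\Psi$ are composed with the same invertible linear map. Invariance follows for admissible norms, and by density for all norms.

(2) We have $\Lambda(H)<\infty$ exactly when $m_H$ is positive definite on some five-dimensional space. This holds exactly when the support of $S$ has at least five points. Since $H$ is linear on every sector over an arc where $S$ vanishes, the support has at most four points exactly when the unit ball is a polygon with at most four sides. By central symmetry, such a polygon is a parallelogram.

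(3) For the $\ell^r$-norm, $h'$ is absolutely continuous and $h''+h>0$ away from the axes. So the oscillation theorem of \S\,\ref{sec:SL} applies. The functions
\[
\phi=\frac{|\xi_1|^r-|\xi_2|^r}{H^r},\qquad\tilde\phi=\frac{\xi_1\xi_2}{H^2}
\]
also have absolutely continuous derivatives on $\mathbb T$. The pointwise identity \eqref{sep} is valid away from the axes. We apply it with $p=r$ to the functions in \eqref{ex:r}, for which $\kappa=r$ and $\kappa=2$. It shows that $\phi$ and $\tilde\phi$ solve \eqref{SL} with $\lambda=2r$ and $\lambda=2r'$, respectively. They are linearly independent, and each has four zeros. Hence $\{\lambda_3,\lambda_4\}=\{2r,2r'\}$.

(4) The set of admissible norms is convex. By Lemmas~\ref{lem:cont} and~\ref{lem:3}, the range of $\Lambda$ on it is an interval contained in $(3,\infty)$. By (2) and density, this interval is unbounded. It remains to find a norm with $\Lambda\le3$.

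Let the unit ball be a regular hexagon. Then $S$ consists of six equal atoms at spacing $\frac\pi3$, and $h$ has the same value at each of them. Consider the six-dimensional space of continuous functions $\psi$ with $\psi''+\psi=0$ between the atoms, and let $\psi_j$ be their values at the atoms. For $\phi=\psi/h$, integration by parts gives
\[
Q_H(\phi)-m_H(\phi)=\int_{\mathbb T}(|\psi'|^2-\psi^2)\dd\theta=\frac2{\sqrt3}\sum_j(\psi_j^2-2\psi_j\psi_{j+1}).
\]
Moreover, $m_H(\phi)=b\sum_j\psi_j^2$ for a constant $b$, and the choice $\psi=h$ shows that $b=\frac2{\sqrt3}$. Therefore
\[
\frac{Q_H(\phi)}{m_H(\phi)}=\frac{\sum_j(\psi_{j+1}-\psi_j)^2}{\sum_j\psi_j^2}.
\]
The Laplacian of the cycle with six vertices has eigenvalues $0,1,1,3,3,4$. Thus $\Lambda\le3$ for this norm.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) For an even integer $r\ge2$ and $\varepsilon>0$, let
\[
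H_\varepsilon(\xi)=\big(\xi_1^r+\dots+\xi_n^r+\varepsilon|\xi|^r\big)^{1/r}.
\]
The Hessian of $H_\varepsilon^r$ is positive definite away from the origin. So $H_\varepsilon$ is admissible, and it is real analytic there. Let $\widetilde H_\varepsilon$ be its restriction to the $(\xi_1,\xi_2)$-plane. By Theorem~\ref{thm:3}, $\Lambda(\widetilde H_\varepsilon)\to2r$ as $\varepsilon\downarrow0$. We choose first $r$ large and then $\varepsilon$ small, so that $k=k(p,\widetilde H_\varepsilon)$ satisfies $\frac1{k-1}<\beta$.

Let $U$ be the corresponding solution from Lemma~\ref{lem:U}, and set $u(x)=U(x_1,x_2)$. The field $\nabla f(\nabla u)$ depends only on $(x_1,x_2)$, and its first two components are those of the planar stress. Hence $u$ solves \eqref{eq} in $\R^n$ with $g=0$. Its gradient is nonzero and homogeneous of degree $\frac1{k-1}<\beta$, so $u\notin C^{1,\beta}_{\rm loc}$.

(2) By John's theorem and linear invariance, it suffices to consider norms with $|\xi|\le H(\xi)\le\sqrt2|\xi|$. Those whose unit ball has distance at least $1+\delta$ from the square form a compact set. By Theorem~\ref{thm:3}, $\Lambda$ is finite and continuous on this set, so it is bounded there by some $\Lambda_\delta$. We take $p_o=\max\{2,\frac12\Lambda_\delta\}$ and apply Theorem~\ref{thm:2}.
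\end{proof}

\end{document}
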